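\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{setup}[theorem]{}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Automorphism groups of sub-maximal rank]{Algebraic varieties with automorphism groups of sub-maximal rank}
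\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to equivariant generically finite covers, the projective varieties of dimension $n \ge 5$ with $n-2$ independent commuting automorphisms of positive entropy. They are abelian varieties, products of an abelian variety and a surface, $\PP^1$-fibrations over abelian varieties, and one-parameter families of torus quotients. Nothing is assumed about the singularities, the Kodaira dimension or the periodic subvarieties. In particular, rationally connected and Calabi--Yau varieties are included.
\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\C$. Let $X$ be a normal projective variety of dimension $n$. An automorphism $g$ of $X$ has {\it positive entropy} if the spectral radius $d_1(g)$ of $g^*$ on $\NS_{\R}(X)$ exceeds $1$, and {\it null entropy} otherwise. A group $G \le \Aut(X)$ is {\it of positive entropy} if all its non-trivial elements are. One expects large commutative groups of positive entropy to come from complex tori. Their size is limited by a theorem of Dinh and Sibony.

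\begin{theorem}[\cite{DS}]\label{DSThm}
Let $G$ be a commutative group of automorphisms of a compact K\"ahler manifold of dimension $n \ge 2$. Its elements of null entropy form a subgroup $N(G)$, and $G/N(G) \cong \Z^{r}$ with $r \le n-1$. When $r = n-1$, the group $N(G)$ is finite.
\end{theorem}

For $r = n-1 \ge 2$, Zhang \cite{Zh13} showed that $X$ is a torus quotient under hypotheses on its singularities and periodic subvarieties. In \cite{Zh16} he showed that $X$ is birational to a torus quotient if it is not rationally connected, or if it is $\Q$-factorial and klt with $K_X$ pseudo-effective.

Hu and Li \cite{HL} began the study of the rank $n-2$. They described the Iitaka fibration when $\kappa(X) = 1$, a cover of $X$ when $X$ is klt with $K_X \equiv 0$, and the base of the maximal rationally connected fibration. Their list leaves weak Calabi--Yau varieties and rationally connected varieties unclassified. They also point out a basic obstacle: in this rank, the nef eigenvectors of $G$ need not add up to a big class. See \cite{Li} for recent work on the case $\kappa(X) > 0$.

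Our main result is the complete classification for $n \ge 5$.

\begin{theorem}\label{ThA}
Let $X$ be a normal projective variety of dimension $n \ge 5$, and let $\Z^{n-2} \cong G \le \Aut(X)$ be of positive entropy. After $G$ is replaced by a finite-index subgroup, there are a projective manifold $Z$ with a biregular action of $G$ and a $G$-equivariant generically finite dominant rational map $Z \dashrightarrow X$, such that one of the following holds.
\begin{itemize}
\item[(1)] $Z$ is an abelian variety.
\item[(2)] $Z = A \times S$ for an abelian variety $A$ and a surface $S$. Moreover $G = G_1 \times G_2$, where $G_1 \cong \Z^{n-3}$ acts only on $A$ and $G_2 \cong \Z$ acts only on $S$.
\item[(3)] There is an equivariant morphism from $Z$ onto an abelian variety of dimension $n-1$, with general fibre $\PP^1$.
\item[(4)] There is a $G$-invariant morphism from $Z$ onto a curve, whose general fibre is equivariantly birational to a finite quotient of an abelian variety.
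\end{itemize}
\end{theorem}

The proof needs the case of maximal rank without any side condition, so we prove that first.

\begin{theorem}\label{ThB}
Let $X$ be a normal projective variety of dimension $n \ge 3$, and let $\Z^{n-1} \cong G \le \Aut(X)$ be of positive entropy. Then $X$ is birational to $A/\Gamma$ for an abelian variety $A$ and a finite group $\Gamma$, and the action of a finite-index subgroup of $G$ lifts to $A$.
\end{theorem}

Here is an arithmetic consequence.

\begin{corollary}\label{CorC}
In Theorem $\ref{ThA}$ or $\ref{ThB}$, suppose that $X$ and $G$ are defined over $\overline{\Q}$. Then every $g \in G$ satisfies the Kawaguchi--Silverman conjecture \cite{KS}: a point of $X(\overline{\Q})$ with Zariski dense $g$-orbit has arithmetic degree $d_1(g)$.
\end{corollary}

\begin{remark}
(1) All four cases of Theorem \ref{ThA} occur, as products show. In case (4) the family need not be isotrivial. Take the $k$-th fibre power of a universal abelian surface over a compact Shimura curve with quaternion algebra $D$. The algebra $M_k(D)$ contains totally real fields of degree $2k$, and their units give an action of rank $2k-1$ in dimension $2k+1$.

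(2) We do not treat the rank $n-2$ when $n \le 4$, nor non-projective K\"ahler manifolds. The bound $n \ge 5$ is used in Lemmas \ref{numII} and \ref{edge} and in Proposition \ref{typeIII}.
\end{remark}

As in \cite{Zh13}, we start from the sum $H$ of the nef eigenvectors of Dinh and Sibony, and from the vanishing of Chern numbers that the action forces. Instead of looking for a minimal model, we remove the finitely many divisors on which $H$ degenerates. We then show that the fundamental group of the complement has an infinite linear representation (Proposition \ref{pi1}). This uses a flatness theorem of Jinnouchi \cite{Ji}. A theorem of Cadorel, Deng and Yamanoi \cite{CDY} turns the representation into an Albanese map.

Two new situations arise in rank $n-2$. If $H$ is not big, we construct the representation on a hyperplane section, where $H$ is big, and extend it to $X$. If $H$ is big but two of its weights are opposite, the second Chern number need not vanish. We then study the Galois conjugates of the eigenvectors. They either force the vanishing after all, or give line bundles with bounded semi-positive metrics. Such line bundles yield a fibration or a torus cover.

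\section{Proof of Theorem \ref{ThB}}

Most of this section also serves for Theorem \ref{ThA}. Throughout, $G \cong \Z^r$ is of positive entropy.

\begin{setup}\label{conv}
{\bf Conventions.} By equivariant resolution we take $X$ smooth. We pass to finite-index subgroups of $G$ freely.

A {\it cover} of $X$ is a projective manifold with an equivariant generically finite morphism onto $X$. The number $d_1(g)$ is the same on a cover. A finite \'etale Galois cover of a $G$-stable open subset of $X$ extends to a cover of $X$: a finite-index subgroup of $G$ lifts by \cite[Lemma 2.4]{Zh13}, and we normalize and resolve.

A {\it fibration} is a dominant rational map $X \dashrightarrow B$ with $0 < \dim B < n$, whose general fibres are irreducible and are permuted by $G$. We may take $B$ inside the Chow variety of $X$ and resolve. The fibration then becomes an equivariant morphism of projective manifolds with biregular actions.

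Put $N = \NS_{\R}(X)$ and fix a very ample class $M$. We write $x \le y$ if $y - x$ is pseudo-effective. Intersection numbers of nef classes are monotone for this order. For a product $R$ of divisor classes, $R \equiv 0$ means that $R$ is orthogonal to all products of divisor classes of complementary degree. We write $\nu$ for the numerical dimension of a nef class.

The cohomology of $X$ is a sum of generalized eigenspaces for characters $\theta : G \to \C^*$. The {\it weight} of such a space is the linear form $\log|\theta|$ on $G \otimes \R$. An intersection number of classes of given weights vanishes unless the weights add up to zero. We refer to this fact by the words ``by weights''.
\end{setup}

The next lemma is a relative form of the construction in \cite[\S 4]{DS}. Let $X \to B$ be an equivariant morphism with connected general fibre $F$ of dimension $e \ge 1$; we allow $B$ to be a point. The group $G$ acts on the image $N_F$ of $N$ in $\NS_{\R}(F)$, preserving intersection numbers. Let $G_F \le G$ be the common kernel of the weights of $N_F$, and let $\Pi$ be their convex hull.

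\begin{lemma}\label{vert}
Suppose that $G/G_F$ has rank $s > 0$. Then $\Pi$ has dimension $s$ and contains $0$ in its relative interior. Each vertex $\chi$ is the weight of a nef common eigenvector $D_\chi \in N_F$. With $m_\chi = \nu(D_\chi)$, we have
$$\sum m_\chi \le e, \qquad \prod D_\chi^{m_\chi} \not\equiv 0 .$$
In particular, $s \le e-1$.
\end{lemma}

\begin{proof}
Since $G$ preserves a lattice in $N_F$, the weights embed $G/G_F$ discretely in a real vector space, and they add up to zero when counted with multiplicity. This gives the first assertion.

The closure of the image of the ample cone of $X$ is a $G$-stable salient cone of nef classes, with interior. Iterating an element $g$ at which $\chi$ is the only largest weight, we see that this cone has a non-zero element of weight $\chi$. The Perron--Frobenius theorem for commuting operators gives $D_\chi$.

Let $R$ be a product of at most $e-2$ of these classes, and let $D, D'$ belong to different vertices. Suppose that $RD \not\equiv 0$ and $RD' \not\equiv 0$ but $RDD' \equiv 0$. By the Hodge index theorem, the curve classes $RDM_1 \cdots M_j$ and $RD'M_1 \cdots M_j$ are proportional for all ample $M_i$. So the ratio of the numbers $RDM_1 \cdots M_{j+1}$ and $RD'M_1 \cdots M_{j+1}$ does not depend on $M_{j+1}$. By symmetry it depends on no $M_i$. This is absurd, as $RD$ and $RD'$ have different weights.

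By induction, $\prod D_\chi^{b_\chi} \not\equiv 0$ whenever $b_\chi \le m_\chi$ and $\sum b_\chi \le e$. If $\sum m_\chi > e$, two such monomials of degree $e$ differ in exactly one factor. They cannot both have weight zero.
\end{proof}

The inequality in the following lemma is \cite[Lemma 2.10]{Zh09}.

\begin{lemma}\label{fib}
Suppose that $X$ has a fibration with base $B$ of dimension $d$. Then $r \le n-2$. If $r = n-2$, the action on $B$ has rank $d-1$ modulo elements of null entropy.

If moreover $2 \le d \le n-2$, a cover of $X$ is equivariantly birational to a product $B' \times F$. Here $G = G_1 \times G_2$, the group $G_1 \cong \Z^{d-1}$ acts only on the $d$-fold $B'$, and $G_2 \cong \Z^{n-d-1}$ acts only on $F$.
\end{lemma}

\begin{proof}
Let $G_1 = G_F$, and let $G_2$ consist of the elements of null entropy on $B$. The product formula \cite{DN} gives $G_1 \cap G_2 = \{1\}$. By Lemma \ref{vert}, $G/G_1$ and $G/G_2$ have ranks at most $n-d-1$ and $d-1$. The first two assertions follow. In the case of equality we may assume that $G = G_1 \times G_2$.

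Let $2 \le d \le n-2$. By Theorem \ref{DSThm} we may assume that $G_2$ acts trivially on $B$. It acts with maximal rank on each fibre $F_b$ over the open set $B^\circ$ where the fibration is smooth. The class $H_F = \sum D_\chi$ is nef and big on these fibres, and $G_1$ fixes it.

Consider the isomorphisms $\varphi : F_b \to F_{b'}$ that commute with $G_2$ and preserve $H_F$. On the fibres we have $M \le C H_F$ for a constant $C$, so their graphs have bounded degree. They therefore form a scheme of finite type over $B^\circ \times B^\circ$. For $b = b'$ they form an algebraic group whose elements have null entropy and commute with $G_2$. By Theorem \ref{DSThm} this group is torsion, hence finite.

The image of our scheme is a constructible equivalence relation on $B^\circ$, and each class is $G_1$-stable. If the general class were not dense, sending $b$ to the closure of its class would give a non-constant $G_1$-invariant rational map on $B$. The first assertion, applied to $B$, excludes this.

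Fix a general fibre $F$, and let $B'$ be a component of $\{(b, \varphi : F \to F_b)\}$ dominating $B$. It is generically finite over $B$. A finite-index subgroup of $G_1$ acts on it by $(b, \varphi) \mapsto (gb, g \circ \varphi)$, and we replace $B'$ by an equivariant smooth projective model. The required map is $(b, \varphi, x) \mapsto \varphi(x)$.
\end{proof}

\begin{setup}\label{slopes}
{\bf Slopes.} Let $\cE$ be a torsion-free sheaf of rank $\rho$, and let $\alpha$ be a non-zero sum of products of $n-1$ nef classes. Harder--Narasimhan filtrations exist for $\alpha$ by \cite{GKP}. The function $s(\alpha) = \mu_{\max,\alpha}(\cE) - \mu_\alpha(\cE)$ is subadditive, homogeneous and $O(\|\alpha\|)$. It is $G$-invariant if $\cE$ is equivariant. Hence:
\begin{equation}\label{S}
\text{if } \inf_{g \in G} \|g^*\alpha\| = 0, \text{ equivariant sheaves are $\alpha$-semistable of slope } 0 .
\end{equation}

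Put $\delta(\cE) = 2\rho c_2 - (\rho-1)c_1^2$. For a filtration with quotients $\cE_a$ of rank $\rho_a$, put $\xi_a = c_1(\cE_a)/\rho_a - c_1(\cE)/\rho$. Then
\begin{equation}\label{add}
\delta(\cE)/\rho = \sum \delta(\cE_a)/\rho_a - \sum \rho_a \xi_a^2 .
\end{equation}

Let $R$ be a product of $n-2$ nef classes and let $P$ be nef with $P^2R > 0$. With slopes taken for $PR$, Langer's form of the Bogomolov inequality \cite[Theorem 5.1]{La} reads
\begin{equation}\label{La}
(P^2R)\,(\delta(\cE) R) + \rho^2 (\mu_{\max} - \mu)(\mu - \mu_{\min}) \ge 0 .
\end{equation}
It holds for real classes too: add small ample classes to make them rational, and use subadditivity.
\end{setup}

\begin{definition}
Let $H$ be a nef and big class on a projective manifold $Y$ of dimension $m \ge 3$. A prime divisor $E$ is {\it null} if $H^{m-1}E = 0$. The null divisors are the divisorial components of the augmented base locus $\mathbf{B}_+(H)$, by \cite{ELMNP}. We write $Y^\circ$ for their complement, and $Y^a = Y \setminus \mathbf{B}_+(H)$. Thus $\pi_1(Y^a) = \pi_1(Y^\circ)$. We shall use the condition
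\begin{equation}\label{star}
H^{m-2} E \equiv 0 \quad \text{for every null divisor } E. \tag{$*$}
\end{equation}
A group is {\it linearly infinite} if it has a finite-dimensional complex representation with infinite image. This property is shared with finite-index subgroups.
\end{definition}

Let $M$ be ample on $Y$. The class $H$ contains a K\"ahler current with analytic singularities along $\mathbf{B}_+(H)$ \cite{Bo}. Take the regularized maximum of its potential with a very negative K\"ahler potential for $H + \ep M$. This gives K\"ahler forms $\omega_\ep \in H + \ep M$ that converge smoothly on compact subsets of $Y^a$ to a K\"ahler form.

Part (2) below is a case of a theorem of Hu and Xiao \cite{HX}. Part (3) is a numerical variant of Flenner's extension theorem \cite{Fl}.

\begin{lemma}\label{null}
\begin{itemize}
\item[(1)] On a suitable complete intersection surface, the null divisors have a negative definite intersection matrix. In particular they are numerically independent. Holomorphic sections over $Y^\circ$ of a reflexive sheaf on $Y$ are rational.
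\item[(2)] A divisor class $x$ with $xH^{m-1} = x^2H^{m-2} = 0$ is a linear combination of null divisors.
\item[(3)] Assume \eqref{star}, and that the union $D$ of the null divisors has simple normal crossings. Then a rational $1$-form that is regular on $Y^\circ$ has logarithmic poles.
\end{itemize}
\end{lemma}

\begin{proof}
(1) For large $t$, the divisorial negative part $E_0$ of $tH - M$ is supported on null divisors. Put $H_\ep = H + \ep M$. For $E$ null we get
$$E_0 E H_\ep^{m-2} \le (tH - M) E H_\ep^{m-2}.$$
The right side is negative for small $\ep$, because $H E H_\ep^{m-2} = O(\ep)\, M E H_\ep^{m-2}$. This gives negative definiteness, also for rational classes near $H_\ep$.

On a general complete intersection surface, the null divisors therefore contract to normal points, by Grauert's criterion. So a section over $Y^\circ$ is meromorphic on each such surface. By Baire's theorem its pole order along each null divisor is finite.

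(2) By the Hodge--Riemann relations, the $\omega_\ep$-harmonic representatives of $x$ tend to zero in $L^2$. So $x$ is orthogonal to all closed forms with compact support in $Y^a$, and it vanishes in $H^2(Y^a, \R)$. The kernel of restriction to $Y^a$ is spanned by the null divisors.

(3) The form generates a saturated subsheaf $L = \OO(P_0 - P)$ of $\Omega_Y^1(\log D)$. Here $P_0$ and $P$ are effective without common component, and $P$ is supported on $D$. Suppose that $P \ne 0$.

Write $H \equiv M_0 + E_0$ with $M_0$ ample and $E_0$ effective; $E_0$ contains $D$. Let $s > 0$ be maximal with $E_0 - sP$ effective. Some component $E$ of $P$ is not in $E_0 - sP$, and then $(H + sL)_{|E}$ is big. Since $H_{|E}$ is not big, the residue map $L_{|E} \to \OO_E$ vanishes. So $L_{|E}$ embeds in the logarithmic cotangent bundle of $E$.

On $E$, choose an ample $M' \le H + sL$. Put $j = \nu(H_{|E})$; by \eqref{star}, $j \le \dim E - 2$. The class $R = H^j M'^{\dim E - 2 - j}$ satisfies $HR \equiv 0$. Hence $(M' - H)^2 R > 0$ and $(M' - H)M'R > 0$. So $L$ is big on a very general complete intersection surface whose ray is close to that of $R$. This contradicts the Bogomolov--Sommese vanishing theorem on that surface.
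\end{proof}

We need two recent results. Recall from \cite{Cam} that a smooth quasi-projective variety $U$ is {\it special} if, on a compactification with simple normal crossing boundary $D$, no rank one subsheaf $L \subset \Omega^p(\log D)$ with $p > 0$ has $\kappa(L) = p$. When such an $L$ exists, it is generically the pullback of the canonical sheaf of the base of its Iitaka fibration.

\begin{theorem}\label{inputs}
\begin{itemize}
\item[(1)] {\rm (\cite[\S 4]{Ji})} Let $H$ be nef and big on $Y$, and let $\cQ$ be a reflexive $H^{m-1}$-stable sheaf with $\delta(\cQ) H^{m-2} = 0$. Then $\cQ$ is locally free and projectively flat on $Y^a$.
\item[(2)] {\rm (\cite[Theorem A]{CDY})} If $U$ is special, every complex linear representation of $\pi_1(U)$ has virtually nilpotent image.
\end{itemize}
\end{theorem}

\begin{proposition}\label{pi1}
Assume \eqref{star}. Let $\cE \ne 0$ be an $H^{m-1}$-semistable torsion-free sheaf on $Y$ with
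$$c_1(\cE)H^{m-1} \ge 0, \qquad c_1(\cE)^2H^{m-2} = c_2(\cE)H^{m-2} = 0 .$$
Suppose that some map $\cE \to \Omega_Y^1$ kills no non-zero subsheaf of non-negative slope. Then $\pi_1(Y^\circ)$ is linearly infinite.
\end{proposition}

\begin{proof}
Suppose not. We may replace $Y^\circ$ by a finite \'etale cover, compactified with simple normal crossing boundary. Its null divisors are the boundary components, and \eqref{star} persists. By \eqref{star}, adding null divisors to a class $x$ changes neither $xH^{m-1}$ nor $x^2H^{m-2}$.

{\it Reduction to rank one.} Apply \eqref{add}, \eqref{La} and the Hodge index theorem to a Jordan--H\"older filtration of $\cE$. They show that the reflexive hull $\cQ$ of the first term satisfies the same numerical conditions as $\cE$. It is stable and maps non-trivially to $\Omega^1_Y$.

By Theorem \ref{inputs}(1), $\cQ$ is projectively flat on $Y^a$. The monodromy is finite, so after passing to a cover $\mathcal{E}nd(\cQ)$ is a trivial bundle of matrix algebras there. The matrix units are rational by Lemma \ref{null}(1). Thus $\cQ \cong L^{\oplus \rho}$ on $Y^\circ$ for a line bundle $L$ on $Y$. After twisting $L$ by null divisors, we have a non-zero map
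$$\theta : L \to \Omega^1_Y, \qquad LH^{m-1} \ge 0, \qquad L^2H^{m-2} = 0 .$$

{\it The case $LH^{m-1} = 0$.} We have $q(Y) = 0$ by our supposition. By Lemma \ref{null}(2), $L$ is torsion on $Y^\circ$. On a further cover, $\theta$ becomes a non-zero regular $1$-form on $Y^\circ$. It is logarithmic by Lemma \ref{null}(3). So $b_1(Y^\circ) > 0$ by \cite{De}, a contradiction.

{\it The case $LH^{m-1} > 0$.} For a metric on $L$ with local weights $\varphi$, put
$$\Theta = i\partial\bar\partial\varphi, \qquad \eta = e^{\varphi}\, i\theta \wedge \bar\theta, \qquad \theta' = \partial\theta + \partial\varphi \wedge \theta .$$
Then $\eta^2 = 0$ and $i\partial\bar\partial\eta = \Theta \wedge \eta + e^\varphi \theta' \wedge \overline{\theta'}$. Hence $\int \Theta \wedge \eta \wedge \omega_\ep^{m-2} \le 0$.

For small $\ep$, $L$ has positive $\omega_\ep$-degree. So by Kazdan and Warner \cite{KW} there is a metric $\varphi_\ep$ with $(\Theta_\ep - \eta_\ep) \wedge \omega_\ep^{m-1} = 0$. As $\Theta_\ep - \eta_\ep$ is primitive, we get for a constant $c > 0$
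$$c\,\|\Theta_\ep - \eta_\ep\|^2_{L^2} = -\int (\Theta_\ep - \eta_\ep)^2 \wedge \omega_\ep^{m-2} \le -\int \Theta_\ep^2 \wedge \omega_\ep^{m-2} \longrightarrow 0 .$$
The weights $\varphi_\ep$ are $\omega_\ep$-subharmonic. The integrals $\int \eta_\ep \wedge \omega_\ep^{m-1}$ are bounded and $\log|\theta|$ is locally integrable. So the $\varphi_\ep$ are locally bounded above on $Y^a$. Along a subsequence, they either tend to $-\infty$ locally uniformly on $Y^a$, or converge in $L^1_{\rm loc}$.

In the first event $\Theta_\ep \to 0$ in $L^2_{\rm loc}(Y^a)$. As in Lemma \ref{null}(2), $L$ is then a combination of null divisors, against $LH^{m-1} > 0$.

In the second event the limit satisfies $\Theta = \eta$ and is smooth by elliptic regularity. Then $\eta$ is closed, which means that $\theta' = 0$. These two equations say that the system of Hodge bundles $L^{1/2} \oplus L^{-1/2}$, with Higgs field a constant multiple of $\theta$, is flat (cf.\ \cite{Sim}). We get a representation $\pi_1(Y^a) \to \mathrm{PU}(1,1)$ and a non-constant equivariant holomorphic map from the universal cover to the disc. The representation has finite image, so some quasi-projective manifold carries a non-constant bounded holomorphic function. This is impossible.
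\end{proof}

\begin{setup}\label{types}
{\bf The three types.} From now on, $(X, G)$ is as in Theorem \ref{ThA} or \ref{ThB}. Apply Lemma \ref{vert} with $B$ a point. List the classes $D_\chi$, each repeated $m_\chi$ times, as $D_1, \dots, D_\nu$, with weights $\chi_1, \dots, \chi_\nu$. Put
$$H = D_1 + \cdots + D_\nu, \qquad D_I = \prod_{i \in I} D_i .$$
Then $\nu = \nu(H) \in \{n-1, n\}$, and each non-zero monomial in the $D_i$ is some $D_I$. If $\nu = n$, then $\sum \chi_i = 0$. There are three possibilities.
\begin{itemize}
\item[(I)] $\nu = n$, and $\chi_i + \chi_j \ne 0$ for all $i \ne j$.
\item[(II)] $\nu = n-1$.
\item[(III)] $\nu = n$, and $\chi_i + \chi_j = 0$ for some $i \ne j$.
\end{itemize}
In maximal rank only type (I) occurs.

In all types, call a prime divisor $E \subset X$ {\it null} if $H^{\nu-1}E \equiv 0$. In type (II), $H$ is big on a general ample divisor $Y$, and null divisors of $X$ restrict to null divisors of $Y$. So by Lemma \ref{null}(1) the null divisors are always numerically independent, and finite in number. They are permuted by $G$, and we assume that each is $G$-stable. Let $U \subset X$ be their complement.
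\end{setup}

\begin{lemma}\label{typeI}
Suppose that $H$ is big, that $K_X^2H^{n-2} = c_2(X)H^{n-2} = 0$, and that $E^2H^{n-2} = 0$ for all null $E$. Then $\pi_1(U)$ is linearly infinite. These hypotheses hold in type {\rm (I)}.
\end{lemma}

\begin{proof}
The Hodge index theorem gives \eqref{star}. The class $H^{n-1}$ is a sum of classes $D_I$ of weights $-\chi_i \ne 0$. So $\Omega^1_X$ is semistable of slope zero by \eqref{S}, and Proposition \ref{pi1} applies. The last assertion holds by weights.
\end{proof}

\begin{lemma}\label{alb}
Suppose that no finite-index subgroup of $G$ fixes a non-constant rational function on $X$.
\begin{itemize}
\item[(1)] The Albanese map of every cover of $X$ is surjective with connected fibres.
\item[(2)] If $\pi_1(U)$ is linearly infinite, some cover $X'$ of $X$, Galois and \'etale over $U$, has $q(X') > 0$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Covers inherit the hypothesis, as one sees by taking symmetric functions. Let $B$ be the intermediate variety in the Stein factorization of the Albanese map. The group $G$ acts on the base of the Iitaka fibration of $B$ through a finite group \cite[Theorem 14.10]{Ue}. So $\kappa(B) = 0$. By \cite{Ka}, $B$ is an abelian variety, and hence it is the Albanese variety.

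(2) We first show that $U$ is special. Let $D$ be the boundary of an equivariant simple normal crossing compactification. Suppose that $L \subset \Omega^p(\log D)$ is saturated of rank one, with $\kappa(L) = p > 0$. For $l$ large and divisible, let $W$ be the space of global sections of $\Omega^p(\log D)^{\otimes l}$. Sending $x$ to the kernel of evaluation at $x$ defines an equivariant rational map to a Grassmannian of $W$. Ratios of sections of $L^{\otimes l}$ factor through it.

The group $G$ acts linearly on $W$, so it has null entropy on the image. By Lemma \ref{fib} the image is a curve. Thus $p = 1$, and $L$ comes from a fibration over a curve $C$. The sections of $L^{\otimes l}$ form a $G$-stable space, of dimension at least two, of $l$-differentials on $C$ with poles of order at most $l$. The complement of the set of poles is therefore a $G$-stable hyperbolic curve. So $G$ acts on $C$ through a finite group, against the hypothesis.

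By Theorem \ref{inputs}(2), a finite \'etale Galois cover $U'$ of $U$ has $b_1(U') > 0$. Extend it to a cover $X'$. The boundary components are null for the pullback of $H$, hence numerically independent. So $b_1(X') = b_1(U') > 0$.
\end{proof}

\begin{setup}
{\bf Proof of Theorem \ref{ThB}}
\end{setup}

By Lemma \ref{fib}, no cover of $X$ has a fibration. In particular the hypothesis of Lemma \ref{alb} holds. By Lemmas \ref{typeI} and \ref{alb}, there is a cover $X'$, Galois over $U$ with group $\Gamma$, such that $q(X') > 0$. Its Albanese map is not a fibration, so it is birational. Both $\Gamma$ and $G$ act on $A = \Alb(X')$, and $X$ is birational to $A/\Gamma$. \qed

\section{Proof of Theorem \ref{ThA}}

Now $n \ge 5$ and $r = n-2$.

We begin with type (II). Here $\Pi$ is a simplex with vertices $\chi_1, \dots, \chi_{n-1}$, and $D_i^2 \equiv 0$. Put
$$\zeta = D_1 \cdots D_{n-1}, \qquad \chi_n = -\sum_{i<n} \chi_i, \qquad R_i = \prod_{j \ne i} D_j, \qquad q_i(x,y) = xyR_i .$$
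Since $\zeta M > 0$, the form $\chi_n$ is a weight of $N$. It may be zero.

The form $q_i$ is Lorentzian on $N/\ker q_i$, and $g^*$ multiplies it by $e^{(\chi_i + \chi_n)(g)}$. The class $D_i$ is a non-zero isotropic eigenvector there. By the classification of isometries of hyperbolic space, the weights of $N/\ker q_i$ are among $\chi_i$, $\chi_n$ and $(\chi_i + \chi_n)/2$. Moreover, if $\chi_i(g) > \chi_n(g)$, then $e^{-j\chi_i(g)} (g^j)^*M$ tends to a positive multiple of $D_i$ in that space.

\begin{lemma}\label{numII}
Assume type {\rm (II)}.
\begin{itemize}
\item[(1)] If $c \in H^4(X, \R)$ is $G$-invariant, then $cH^{n-3}x = 0$ for all $x \in N$.
\item[(2)] If $x \in N$ is $G$-invariant, then $xH^{n-2}M$ is a positive multiple of $x\zeta$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) By weights, it suffices to show that $-\sum_{i \in I} \chi_i \notin \Pi$ when $|I| = n-3$. Let $p_1, \dots, p_{n-1}$ be the barycentric coordinates of $0$. Those of $\chi_n \in \Pi$ are $np_i - 1$, so $p_i \ge 1/n$ for all $i$. For $i \in I$, the $i$-th coordinate of $-\sum_{I} \chi_j$ is $(n-2)p_i - 1$. If this point were in $\Pi$, we would get
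$$1 = \sum p_i \ge \frac{n-3}{n-2} + \frac{2}{n},$$
that is, $n \le 4$.

(2) We must compute $q_i(x, M)$. Note that $\chi_i + \chi_n \ne 0$, since any $n-2$ vertices are linearly independent. If $\chi_n \ne 0$, then $0$ is not a weight of $N/\ker q_i$, so $q_i(x, M) = 0 = x\zeta$. If $\chi_n = 0$, choose $g$ with $\chi_i(g) > 0$. Then $q_i(x, M) = q_i(x, e^{-j\chi_i(g)}(g^j)^*M)$ for all $j$. The limit is a positive multiple of $q_i(x, D_i) = x\zeta$.
\end{proof}

\begin{lemma}\label{ssII}
Assume type {\rm (II)}, and let $\cE$ be an equivariant $\zeta$-semistable torsion-free sheaf. Then $\cE_{|Y}$ is $H^{n-2}$-semistable for general $Y \in |2M|$.
\end{lemma}

\begin{proof}
We first show that $\cE$ is $MR_i$-semistable. For a nef class $P$, write $s(P)$ for the number $s(PR_i)$ of \ref{slopes}. Suppose that $q_i(P,P) = 1$, and consider the Harder--Narasimhan filtration for $PR_i$. By weights, $\delta(\cE)R_i = 0$. So \eqref{add} and \eqref{La} give $\sum \rho_a q_i(\xi_a, \xi_a) \ge 0$.

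We have $q_i(\xi_1, P) = s(P)$ and $|q_i(\xi_a, P)| \le \rho\, s(P)$ for all $a$. Hence the component of $\xi_1$ in the negative definite space $P^\perp$ has length at most $Cs(P)$, where $C$ depends only on $\rho$. If $P'$ is another normalized nef class, at hyperbolic distance $t$ from $P$, then
$$s(P') \ge q_i(\xi_1, P') \ge s(P)(\cosh t - C \sinh t).$$
Subdividing the segment from $P$ to $P'$, we obtain
\begin{equation}\label{gron}
s(P') \ge e^{-Ct} s(P).
\end{equation}

As $\chi_i$ is a vertex, there is $g \in G$ with $\chi_i(g) < 0$ and $\chi_i(g) \le \chi_n(g)$. Put
$$P_j = D_i + e^{-j\chi_n(g)} (g^j)^*M .$$
Then $q_i(P_j, P_j) \ge 2\zeta M > 0$, and $q_i(P_j, M)$ grows at most polynomially. So the distance between the rays of $P_j$ and $M$ is $O(\log j)$. On the other hand $s(D_i) = 0$, so invariance and subadditivity give $s(P_j) \le e^{j\chi_i(g)} s(M)$. By \eqref{gron}, $s(M) = 0$.

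Summing over $i$, we see that $\cE$ is $YH^{n-2}$-semistable. We finish with the restriction argument of Bogomolov and Langer. Let $\mathcal{T}$ be a torsion-free quotient of $\cE_{|Y}$ of rank $t$ with $0 < t < \rho$. Let $\cF$ be the kernel of $\cE \to \mathcal{T}$, and put $v = Y^2H^{n-2} > 0$. Then
$$\delta(\cF)H^{n-2} = -t(\rho - t)v + 2t\rho\,\bigl(\mu(\mathcal{T}) - \mu(\cE_{|Y})\bigr).$$
Since $\cE(-Y) \subset \cF \subset \cE$, the sheaf $\cF$ has $\mu_{\max} - \mu \le tv/\rho$ and $\mu - \mu_{\min} \le (\rho - t)v/\rho$. Now \eqref{La} gives $\mu(\mathcal{T}) \ge \mu(\cE_{|Y})$.
\end{proof}

\begin{lemma}\label{trace}
Assume type {\rm (II)}. For very general $Y \in |2M|$, every null divisor of $Y$ is cut out by a null divisor of $X$.
\end{lemma}

\begin{proof}
Let $Y_1, Y_2 \in |M|$ and $Y_3 \in |2M|$ be very general, with equations $s_1, s_2, s_3$. Call a null divisor of $Y_2$ {\it free} if it lies in no null divisor of $X$.

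A free divisor $T$ deforms with $Y_2$, and its deformations sweep out $X$. Indeed, if they stayed in a prime divisor $E$, then $T = E \cap Y_2$ by Bertini's theorem, and $E$ would be null. By Bertini's theorem again, the part of the total space of this family lying over $Y_1$ is irreducible. It dominates both $Y_1$ and the parameter space. So $T \cap Y_1$ has a point $p$ lying neither on $Y_3$ nor on a null divisor of $Y_1$. The same holds with $Y_1$ and $Y_2$ exchanged.

Let $Y$ be a very general member of the pencil $s_1s_2 = ts_3$, and let $T'$ be a null divisor of $Y$. After a finite base change, $T'$ extends to a divisor $\mathcal{D}$ on the total space. Its specialization $T_0$ at $t = 0$ is an effective cycle with $H^{n-2}T_0 = 0$. So the components of $T_0$ are null divisors of $Y_1$ or $Y_2$.

Suppose that one of them, say $T \subset Y_2$, is free, and take $p$ as above. Near $p$ the total space has an equation $s_1s_2 = u^e$, so $\mathcal{D}$ is $\Q$-Cartier there. Hence $\mathcal{D} \cap Y_1$ contains a divisor of $Y_1$ through $p$. This divisor is a component of $T_0$, against the choice of $p$.

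Thus $T_0$ is numerically $\sum a_j E_j Y$ for null divisors $E_j$ of $X$. The class $T' - \sum a_j E_{j|Y}$ is orthogonal to all products of divisor classes from $X$. By the Lefschetz theorem these divisor classes span $\NS_{\R}(Y)$. By Lemma \ref{null}(1), $T' = \sum a_j E_{j|Y}$ as divisors.
\end{proof}

\begin{proposition}\label{typeII}
In type {\rm (II)}, either $\pi_1(U)$ is linearly infinite, or $X$ has a fibration whose general fibre is a rational curve.
\end{proposition}

\begin{proof}
Suppose that $K_X\zeta < 0$. Apply \cite{MM} to complete intersection curves whose rays are close to that of $(H + \ep M)^{n-1}$. Since $(H + \ep M)^n = O(\ep)$, the variety $X$ is covered by rational curves $C$ with $(H + \ep M)C = O(\ep)$. These have bounded degree, so $HC = 0$ once $\ep$ is small. The nef reduction of $H$ \cite{nef} therefore has fibres of positive dimension. Its base has dimension at least $\nu(H) = n-1$. It is equivariant, because $G$ permutes the $H$-trivial curves. This is the required fibration.

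Suppose that $K_X\zeta \ge 0$. Let $\cE \subset \Omega^1_X$ be the maximal destabilizing subsheaf for $\zeta$. It is equivariant and $c_1(\cE)\zeta \ge 0$. Take $Y \in |2M|$ very general, so that $H_{|Y}$ is nef and big.

By Lemma \ref{trace}, $Y^\circ = Y \cap U$. Lemma \ref{numII}(1) and the Hodge index theorem give \eqref{star} on $Y$. By Lemmas \ref{numII} and \ref{ssII}, $\cE_{|Y}$ is semistable and satisfies the numerical hypotheses of Proposition \ref{pi1}. The kernel of $\cE_{|Y} \to \Omega^1_Y$ lies in $\OO_Y(-Y)$, which has negative slope. So $\pi_1(Y^\circ)$ is linearly infinite. Finally, $\pi_1(Y^\circ) = \pi_1(U)$ by the Lefschetz theorem for quasi-projective manifolds \cite{GM}.
\end{proof}

We turn to type (III). The linear relations among the $n$ weights form a space of dimension two, and we know two independent ones. So we may name the weights
$$\chi_1, \dots, \chi_k, \ \psi, \ -\psi \qquad (k = n-2 \ge 3),$$
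where $\sum \chi_i = 0$ is the only relation among $\chi_1, \dots, \chi_k, \psi$. Call the corresponding classes $D_1, \dots, D_k, D_+, D_-$. All have square zero. The polytope $\Pi$ is a bipyramid over a simplex. Since $k \ge 3$, every pair of vertices other than $\{\psi, -\psi\}$ spans an edge.

The last part of the next proof adapts the construction of Green currents in \cite{Ca, DS2}.

\begin{lemma}\label{edge}
Assume type {\rm (III)}. Let $y \in N \otimes \C$ be a common eigenvector of weight $\chi \ne 0$. Then one of the following holds.
\begin{itemize}
\item[(1)] $\chi$ is a vertex and $y \in \C D_\chi$.
\item[(2)] $\chi$ is the midpoint of an edge, with classes $D, D'$ at its ends. There is $\ep > 0$ such that, for all $s > 0$ and $x \in \{\pm\re y, \pm\im y\}$, the class $sD + s^{-1}D' + \ep x$ contains a closed positive current with bounded potentials. In particular this class is nef.
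\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $yH^{n-1} = 0$. Null divisors have weight zero, so $y\bar{y}H^{n-2} < 0$ by the Hodge index theorem and Lemma \ref{null}(2). By weights, $2\chi$ is the sum of two distinct vertices. If instead $yH^{n-1} \ne 0$, then $\chi$ is a vertex and $y$ has the same character as $D_\chi$. Subtracting a multiple of $D_\chi$ and using the first case, we get (1).

Let $\chi$ be the midpoint of an edge. As $H$ is big, $\pm\re y$ and $\pm\im y$ are at most $CH$. Applying $g^*$, we find $C'$ with
$$x \le C' e^{-\chi(g)} g^*H \qquad \text{for all } g \in G .$$
Choose $w \in G \otimes \R$ that attains its maximum on $\Pi$ exactly along the edge; then $\chi(w) > 0$. Choose $w_s$ at which the weight of $D$ exceeds $\chi$ by $\log s$. Let $g$ be a nearest lattice point to $jw + w_s$, and let $j \to \infty$. We get $x \le C''(sD + s^{-1}D')$, with $C''$ independent of $s$.

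It remains to find a current with bounded potentials in every pseudo-effective class $z$ of $W = \langle D, D', \re y, \im y \rangle$. Let $g_j \in G$ be a nearest lattice point to $jw$, and put $\lambda_j = e^{\chi(g_j)}$. On $W$, the operators $\lambda_j^{-1}g_j^*$ and their inverses are bounded. So $z = \lambda_j^{-1}g_j^*z_j$ for a bounded sequence of pseudo-effective classes $z_j$.

Choose smooth representatives $\vartheta(\cdot)$ linearly on $W$, and positive currents $\vartheta(z_j) + dd^c\varphi_j$ with $\sup \varphi_j = 0$. The elements $g_{j+1}g_j^{-1}$ lie in a finite set. Telescoping gives
$$\lambda_j^{-1}g_j^*\vartheta(z_j) = \vartheta(z) + dd^c u_j, \qquad |u_j| \le C\lambda_j^{-1} \sum_{l \le j} \lambda_l = O(1).$$
By Skoda's uniform integrability, $\int e^{-a\varphi_j}$ is bounded for some $a > 0$. The Jacobians of $g_j^{-1}$ are $e^{O(j)}$, so $\int e^{-a\varphi_j \circ g_j} \le e^{O(j)}$. By Jensen's inequality, $\|\varphi_j \circ g_j\|_{L^1} = O(j) = o(\lambda_j)$. Hence any limit of the positive currents $\vartheta(z) + dd^c(u_j + \lambda_j^{-1}\varphi_j \circ g_j)$ has bounded potentials.
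\end{proof}

\begin{proposition}\label{typeIII}
In type {\rm (III)}, either $\pi_1(U)$ is linearly infinite, or $X$ has a fibration.
\end{proposition}

\begin{proof}
We may assume that $X$ has no fibration and that $q(X) = 0$. Let $\theta_j$ be the character of $D_j$, for $1 \le j \le k$. For $\sigma \in \Aut(\C)$, the conjugate $\sigma D_j \in \NS(X) \otimes \C$ is an eigenvector with character $\sigma\theta_j$.

{\it Step 1: the weights of the conjugates.} Suppose that $\sigma D_j$ has weight $0$ or $\pm\psi$. Then $(\sigma\theta_j)^{-1}$ is a character of $N \otimes \C$: it is that of $\overline{\sigma D_j}$ or, by Lemma \ref{edge}(1), that of $D_\mp$. Hence $\theta_j^{-1}$ is one too. This is impossible, since $-\chi_j \notin \Pi$ for $k \ge 3$.

By Lemma \ref{edge}, the weight of $\sigma D_j$ is thus either $(\chi_a + \chi_b)/2$, with $a = b$ allowed, or $(\chi_a \pm \psi)/2$. Call these weights {\it pure} and {\it mixed}. As $\theta_1 \cdots \theta_k = 1$, the weights of $\sigma D_1, \dots, \sigma D_k$ add up to zero. So all the $\chi_a$ occur in this sum with the same coefficient, which must be $1$ or $1/2$. In the first case all $k$ weights are pure. In the second case all are mixed, each $\chi_a$ occurs exactly once, and both signs occur.

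{\it Step 2: the case where some $\sigma$ gives mixed weights.} Let $\sigma D_j$ have weight $(\chi_{a_j} + e_j\psi)/2$, where $e_j$ is a sign. For $x_j \in \{\pm\re\sigma D_j, \pm\im\sigma D_j\}$, put
$$P_j = sD_{e_j} + s^{-1}D_{a_j} + \ep x_j .$$
For a fixed small $\ep$ and all $s > 0$, Lemma \ref{edge} shows that $P_j$ is nef and lies between positive multiples of $D_{e_j} + D_{a_j}$.

Say $e_1 = +$. Then $P_1 \cdots P_k D_+$ is bounded by a sum of monomials of degree $n-1$ that contain both $D_+$ and $D_{a_1}$. The weights of these monomials are linearly independent, so one element of $G$ contracts them all. Thus \eqref{S} applies to $P_1 \cdots P_kD_+$, and likewise to $P_1 \cdots P_kD_-$.

Let $\cE$ be an equivariant vector bundle. By \eqref{La} with $P = D_+ + D_-$, we have $\delta(\cE)P_1 \cdots P_k \ge 0$. By weights and $D_\pm^2 \equiv 0$, this reads
$$\ep^k\, \delta(\cE)\, x_1 \cdots x_k + s^{-k}\, \delta(\cE)\, D_1 \cdots D_k \ge 0 .$$
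Let $s \to \infty$ and change the sign of $x_1$. We get $\delta(\cE)x_1 \cdots x_k = 0$ for all choices of the $x_j$. So $\delta(\cE)\,\sigma D_1 \cdots \sigma D_k = 0$. The class $\delta(\cE)$ is rational, hence $\delta(\cE)D_1 \cdots D_k = 0$. By weights, $\delta(\cE)H^{n-2} = 0$.

Take for $\cE$ the bundles $\Omega^1_X$, $\OO \oplus \OO(K_X)$ and $\OO \oplus \OO(E)$ with $E$ null. Then Lemma \ref{typeI} applies, and we are done.

{\it Step 3: the case where all conjugates have pure weight.} The span of all the $\sigma D_j$ is $V \otimes \C$ for a rational subspace $V \subset N$. Put $H_0 = D_1 + \cdots + D_k$. By Lemma \ref{edge}, every line bundle $L$ in a small open cone around $H_0$ in $V$ has a semi-positive metric with bounded weights.

We claim that $\chi(X, K_X + lL) = 0$ for all $l$. The argument follows Lazi\'c and Peternell \cite{LP}. Suppose that the claim fails. By the hard Lefschetz theorem of \cite{DPS}, $H^0(\Omega_X^{n-i} \otimes L^{\otimes l})$ surjects onto $H^i(K_X + lL)$. So for some $p$ there are non-zero maps $L^{\otimes -l} \to \Omega^p_X$ for infinitely many $l$. Let $\cF$ be the subsheaf generated by their images. Exterior products of these maps give effective divisors $T_l \equiv c_1(\cF) + lL$ for infinitely many $l$.

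Put $\alpha = D_1 \cdots D_kD_+$. Then $L\alpha = 0$ by weights, and $c_1(\cF)\alpha \le 0$ by \eqref{S}. So the components of the $T_l$ belong to the $G$-stable set of prime divisors of $\alpha$-degree zero. If this set were finite, the $T_l$ would have weight zero, and so would $L$. Hence it is infinite.

As $q(X) = 0$, the rational functions whose polar divisor has $\alpha$-degree zero form a $G$-stable field larger than $\C$. Its transcendence degree is less than $n$, because big divisors have positive $\alpha$-degree. This gives a fibration, a contradiction. The claim is proved.

By Riemann--Roch, the claim gives $\chi(\OO_X) = 0$ and $(K_X^2 + c_2(X))H_0^{n-2} = 0$. By weights,
\begin{equation}\label{todd}
(K_X^2 + c_2(X))H^{n-2} = 0 .
\end{equation}
Since $\chi(\OO_X) = 0$, $X$ is not rationally connected. Having no fibration, it is not uniruled. So $K_X$ is pseudo-effective \cite{BDPP}.

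We conclude along the lines of \cite{Zh13, Zh16}. We have $K_XH^{n-1} = 0$, and a non-zero class in the closed movable cone has positive degree against $H^{n-1}$ \cite[Lemma 2.2]{NZ}. By the divisorial Zariski decomposition, $K_X$ is $\Q$-linearly equivalent to an effective combination $E_0$ of null divisors.

Choose a klt boundary in the class $H$. By \cite{BCHM}, $K_X + H \equiv H + E_0$ has an ample model $X_0$. By \cite{FKL}, its positive part on every resolution is the pullback of $H$. So $X \to X_0$ is a morphism, $H$ comes from an ample class, and the contracted divisors are the null divisors. Thus $X_0$ has canonical singularities and $K_{X_0} \sim_{\Q} 0$.

Let $X_1 \to X_0$ be a resolution that is crepant in codimension two. Euler characteristics of line bundles from $X_0$ agree on $X$ and $X_1$, so \eqref{todd} holds on $X_1$. There it says that $c_2(X_1)H^{n-2} = 0$. Against ample classes, the orbifold second Chern class of $X_0$ is non-negative and at most $c_2(X_1)$ \cite{SW}. Hence it vanishes. By \cite{LT}, $X_0$ is the quotient of an abelian variety by a finite group acting freely in codimension one. Finally, $U$ and the smooth locus of $X_0$ are isomorphic in codimension one. So $\pi_1(U)$ contains $\Z^{2n}$ with finite index.
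\end{proof}

\begin{setup}
{\bf Proof of Theorem \ref{ThA}}
\end{setup}

Suppose that a finite-index subgroup of $G$ fixes a non-constant rational function. Then $X$ has a fibration over a curve, on which we may assume that $G$ acts trivially. By the product formula, $G$ acts on the general fibre with positive entropy, hence with maximal rank. Theorem \ref{ThB} gives case (4). From now on we assume that there is no such function.

We shall use two observations, each of which follows from Lemma \ref{fib} and Theorem \ref{ThB}.
\begin{itemize}
\item[(a)] If a cover of $X$ has a fibration with $2 \le \dim B \le n-2$, we are in case (1) or (2). Indeed, both factors in Lemma \ref{fib} carry actions of maximal rank, and at most one is a surface.
\item[(b)] If a cover of $X$ has a fibration in rational curves, we are in case (3). Indeed, the base carries an action of maximal rank, and we pull the fibration back to its abelian cover.
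\end{itemize}

When $H$ is big, no invariant class of moving curves or moving divisors exists, by weights. So in type (III) any fibration is as in (a). By Lemma \ref{typeI} and Propositions \ref{typeII} and \ref{typeIII}, we may therefore assume that $\pi_1(U)$ is linearly infinite.

By Lemma \ref{alb}, some cover has positive irregularity, and all covers have irregularity at most $n$. Replace $X$ by a cover with the largest irregularity $q$. Then $a : X \to A = \Alb(X)$ is surjective with connected fibres. If $q = n$, we are in case (1). If $2 \le q \le n-2$, we apply (a).

For the remaining two values of $q$ we use the following fact. Suppose that a morphism from a projective manifold onto an abelian variety $A$ has connected fibres $F$ and is smooth outside a subset of $A$ of codimension at least two. The monodromy on $H^1(F, \Z)$ is then abelian, hence finite by \cite[\S 4.2]{De}. So after an \'etale base change, the total space has irregularity $\dim A + q(F)$.

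{\it The case $q = n-1$.} The action on $A$ has maximal rank, so $A$ has no periodic divisor \cite[Theorem 1.2]{Zh13}. Hence $a$ is smooth in codimension one on $A$. By the maximality of $q$, the general fibre is $\PP^1$. We are in case (3).

{\it The case $q = 1$.} We show that it does not occur. Here $G$ acts on the elliptic curve $A$ through an infinite group. So every orbit is dense, and $a$ is smooth. Let $F$ be a very general fibre. Its class is invariant, so $X$ has type (II). Since $F$ moves, $FH^{n-2}M > 0$. Lemma \ref{numII}(2) gives $F\zeta > 0$. Thus $H_{|F}$ is nef and big, and $\chi_n = 0$.

The null divisors of the very general fibres sweep out a $G$-stable divisor $E$. By Lemma \ref{numII}(1), $E^2H^{n-3}F = 0$, so \eqref{star} holds on $F$. By the same lemma, $c_1(F)^2$ and $c_2(F)$ are orthogonal to $H^{n-3}$. The class $H^{n-2}F$ is a sum of classes $R_iF$ of weight $-\chi_i \ne 0$. Applying \eqref{S} to $\Omega^p_{X/A}$ and using the relative Harder--Narasimhan filtration, we see that each $\Omega^p_F$ is semistable of slope zero.

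By Proposition \ref{pi1}, $\pi_1(F^\circ)$ is linearly infinite. Moreover $F^\circ$ is special: a rank one sheaf of logarithmic forms with $\kappa > 0$ would give a subsheaf of $\Omega^p_F$ of positive slope. As in Lemma \ref{alb}(2), a finite \'etale cover of $F^\circ$ has a compactification with positive irregularity. We may take it to correspond to a characteristic subgroup $K \le \pi_1(F^\circ)$.

The map $X \setminus E \to A$ is topologically locally trivial over a Zariski open set, hence everywhere by the action of $G$. So $\pi_1(X \setminus E)/K$ is an extension of $\Z^2$ by a finite group. It has a torsion-free normal subgroup of finite index. The corresponding cover of $X$ is smooth over an elliptic curve, and its fibres have positive irregularity. By the fact above, a further cover has irregularity at least two. This contradicts the maximality of $q$. \qed

\begin{setup}
{\bf Proof of Corollary \ref{CorC}}
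\end{setup}

By spreading out and specializing, we may take the covering variety and its structure to be defined over $\overline{\Q}$. The conjecture is unaffected by iteration, and by equivariant generically finite maps between varieties with biregular actions \cite[Lemma 2.5]{MZ}.

It holds for abelian varieties \cite{Si} and for surface automorphisms \cite{Kg}. This settles the case of Theorem \ref{ThB} and cases (1) and (2) of Theorem \ref{ThA}, since both degrees of a product are the maxima of those of the factors. In case (3), $g$ has the same first dynamical degree on $Z$ and on the base. The arithmetic degree of a point is at least that of its image and at most $d_1(g)$, so this case follows from that of abelian varieties. In case (4) no orbit is dense. \qed

\begin{thebibliography}{99}

\bibitem{nef} T.~Bauer, F.~Campana, T.~Eckl, S.~Kebekus, T.~Peternell, S.~Rams, T.~Szemberg and L.~Wotzlaw, A reduction map for nef line bundles, \emph{Complex Geometry} (G\"ottingen, 2000), Springer, 2002.

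\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem{Bo} S.~Boucksom, Divisorial Zariski decompositions on compact complex manifolds, Ann. Sci. \'Ecole Norm. Sup. \textbf{37} (2004).

\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un and T.~Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. \textbf{22} (2013).

\bibitem{CDY} B.~Cadorel, Y.~Deng and K.~Yamanoi, Hyperbolicity and fundamental groups of complex quasi-projective varieties (III): applications, arXiv:2512.20360; see also arXiv:2212.12225.

\bibitem{Cam} F.~Campana, Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des vari\'et\'es k\"ahl\'eriennes compactes, J. Inst. Math. Jussieu \textbf{10} (2011).

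\bibitem{Ca} S.~Cantat, Dynamique des automorphismes des surfaces $K3$, Acta Math. \textbf{187} (2001).

\bibitem{De} P.~Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES \textbf{40} (1971).

\bibitem{DPS} J.-P.~Demailly, T.~Peternell and M.~Schneider, Pseudo-effective line bundles on compact K\"ahler manifolds, Internat. J. Math. \textbf{12} (2001).

\bibitem{DN} T.-C.~Dinh and V.-A.~Nguy\^en, Comparison of dynamical degrees for semi-conjugate meromorphic maps, Comment. Math. Helv. \textbf{86} (2011).

\bibitem{DS} T.-C.~Dinh and N.~Sibony, Groupes commutatifs d'automorphismes d'une vari\'et\'e k\"ahl\'erienne compacte, Duke Math. J. \textbf{123} (2004).

\bibitem{DS2} T.-C.~Dinh and N.~Sibony, Green currents for holomorphic automorphisms of compact K\"ahler manifolds, J. Amer. Math. Soc. \textbf{18} (2005).

\bibitem{ELMNP} L.~Ein, R.~Lazarsfeld, M.~Musta\c{t}\u{a}, M.~Nakamaye and M.~Popa, Restricted volumes and base loci of linear series, Amer. J. Math. \textbf{131} (2009).

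\bibitem{Fl} H.~Flenner, Extendability of differential forms on non-isolated singularities, Invent. Math. \textbf{94} (1988).

\bibitem{FKL} M.~Fulger, J.~Koll\'ar and B.~Lehmann, Volume and Hilbert function of $\R$-divisors, Michigan Math. J. \textbf{65} (2016).

\bibitem{GM} M.~Goresky and R.~MacPherson, \emph{Stratified Morse Theory}, Springer, 1988.

\bibitem{GKP} D.~Greb, S.~Kebekus and T.~Peternell, Movable curves and semistable sheaves, Int. Math. Res. Not. (2016).

\bibitem{HL} F.~Hu and S.~Li, Free abelian group actions on normal projective varieties: sub-maximal dynamical rank case, Canad. J. Math. \textbf{73} (2021); arXiv:1907.00229.

\bibitem{HX} J.~Hu and J.~Xiao, Numerical characterization of the hard Lefschetz classes of dimension two, preprint, 2023.

\bibitem{Ji} S.~Jinnouchi, The Kobayashi--Hitchin correspondence for nef and big classes, arXiv:2603.10312.

\bibitem{Kg} S.~Kawaguchi, Projective surface automorphisms of positive topological entropy from an arithmetic viewpoint, Amer. J. Math. \textbf{130} (2008).

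\bibitem{KS} S.~Kawaguchi and J.~H.~Silverman, On the dynamical and arithmetic degrees of rational self-maps of algebraic varieties, J. Reine Angew. Math. \textbf{713} (2016).

\bibitem{Ka} Y.~Kawamata, Characterization of abelian varieties, Compositio Math. \textbf{43} (1981).

\bibitem{KW} J.~L.~Kazdan and F.~W.~Warner, Curvature functions for compact $2$-manifolds, Ann. of Math. \textbf{99} (1974).

\bibitem{La} A.~Langer, Semistable sheaves in positive characteristic, Ann. of Math. \textbf{159} (2004).

\bibitem{LP} V.~Lazi\'c and T.~Peternell, Abundance for varieties with many differential forms, \'Epijournal G\'eom. Alg\'ebrique \textbf{2} (2018).

\bibitem{Li} S.~Li, Free abelian group actions on projective fibered varieties, arXiv:2610.25778.

\bibitem{LT} S.~Lu and B.~Taji, A characterization of finite quotients of abelian varieties, Int. Math. Res. Not. (2018).

\bibitem{MZ} S.~Meng and D.-Q.~Zhang, Kawaguchi--Silverman conjecture for certain surjective endomorphisms, Doc. Math. \textbf{27} (2022).

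\bibitem{MM} Y.~Miyaoka and S.~Mori, A numerical criterion for uniruledness, Ann. of Math. \textbf{124} (1986).

\bibitem{NZ} N.~Nakayama and D.-Q.~Zhang, Polarized endomorphisms of complex normal varieties, Math. Ann. \textbf{346} (2010).

\bibitem{SW} N.~I.~Shepherd-Barron and P.~M.~H.~Wilson, Singular threefolds with numerically trivial first and second Chern classes, J. Algebraic Geom. \textbf{3} (1994).

\bibitem{Si} J.~H.~Silverman, Arithmetic and dynamical degrees on abelian varieties, J. Th\'eor. Nombres Bordeaux \textbf{29} (2017).

\bibitem{Sim} C.~T.~Simpson, Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization, J. Amer. Math. Soc. \textbf{1} (1988).

\bibitem{Ue} K.~Ueno, \emph{Classification Theory of Algebraic Varieties and Compact Complex Spaces}, Lecture Notes in Math. \textbf{439}, Springer, 1975.

\bibitem{Zh09} D.-Q.~Zhang, A theorem of Tits type for compact K\"ahler manifolds, Invent. Math. \textbf{176} (2009).

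\bibitem{Zh13} D.-Q.~Zhang, Algebraic varieties with automorphism groups of maximal rank, Math. Ann. \textbf{355} (2013); arXiv:1201.2338.

\bibitem{Zh16} D.-Q.~Zhang, $n$-dimensional projective varieties with the action of an abelian group of rank $n-1$, Trans. Amer. Math. Soc. \textbf{368} (2016); arXiv:1412.5779.

\end{thebibliography}
\end{document}
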